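\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\widetilde}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Packing dimension of singular spectral measures]{On the packing dimension of singular spectral measures of analytic quasiperiodic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

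\begin{abstract}
We consider one-frequency Schrödinger operators with an arbitrary analytic potential and with frequency in an explicit set of full measure. We prove that, for almost every phase, the singular part of every spectral measure has zero packing dimension, and that every state in the singular subspace spreads more slowly than any power of time, at all large times.

The main case is that of critical energies, which we treat for every value of the acceleration. We show that, at almost every critical energy with respect to the density of states, transfer matrices of length at most $k$ reach size $k^{c\log\log k}$, although the Lyapunov exponent vanishes.
\end{abstract}
\maketitle

\section{Introduction}

An \emph{analytic one-frequency Schrödinger operator} acts on $\ell^2(\Z)$ by
\begin{equation}
\label{eq: operator}
(H_\theta u)_n = u_{n+1} + u_{n-1} + V(\theta + n\alpha)u_n,
\end{equation}
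where the \emph{potential} $V$ is a real analytic function on $\T = \R/\Z$, the \emph{frequency} $\alpha$ is irrational, and $\theta \in \T$ is the \emph{phase}. By the global theory of A. Avila \cite{Av15}, the energies in the spectrum are of three kinds: subcritical, critical and supercritical (see Section \ref{sc: lyapunov}).

A basic problem is to determine the dimensions of the spectral measures of \eqref{eq: operator} and the closely related rate at which a wave packet $e^{-itH_\theta}\psi$ spreads. We will be concerned with the \emph{packing dimension} of a finite measure $\mu$ on $\R$,
\[ \dim_P(\mu) = \inf\{\dim_P(X) \mid \mu(\R \setminus X) = 0\}. \]
It bounds the Hausdorff dimension from above. Zero Hausdorff dimension means that the measure is very concentrated along some sequence of scales, whereas zero packing dimension requires this at all small scales.

For Diophantine frequencies, the spectral measures are absolutely continuous on the subcritical energies \cite{El, AJ, Av23}. On the supercritical energies they have zero Hausdorff dimension, by works of S. Jitomirskaya and Y. Last \cite{JL} and B. Simon \cite{Si}. Upper bounds on transport in this regime were obtained by D. Damanik and S. Tcheremchantsev \cite{DT}, and the dependence of finer dimensions on the frequency was analyzed by S. Jitomirskaya and S. Zhang \cite{JZ}. These results use the positivity of the Lyapunov exponent.

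Much less is known at critical energies, where the exponent vanishes. Most results concern the \emph{critical almost Mathieu operator}, $V(\theta) = 2\cos 2\pi\theta$, whose whole spectrum is critical. Even for this operator, the dimension of the spectral measures appears as an open problem in the survey \cite{JM}. Its spectrum has Hausdorff dimension at most $1/2$ \cite{BJK}. For exponentially Liouville frequencies, the spectrum has Hausdorff dimension zero \cite{ALSZ}, while the spectral measures have packing dimension one \cite{JZ}. For frequencies whose partial quotients are all large, B. Helffer and J. Sjöstrand \cite{HS} developed a semiclassical description of the spectrum, following the predictions of M. Wilkinson \cite{Wi}, and J. Bourgain \cite{Bo} observed that Hölder continuity of the Lyapunov exponent can fail at Diophantine frequencies. Both the exponentially Liouville frequencies and those with only large partial quotients form sets of measure zero.

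Two recent works treat the same operator at almost every frequency. Y. Qu and P. Wang \cite{QW} proved that the spectrum has positive Hausdorff dimension and, by analogy with Sturmian potentials, expected the same for the density of states measure \cite[Remark 1.2]{QW}. J. Li and J. You \cite{LY} proved that the phase-averaged second moment of the position grows like $t^{1+o(1)}$.

Here we settle the dimension problem for every analytic potential, at almost every frequency and phase. There are no intermediate dimensions: each spectral measure is the sum of an absolutely continuous measure and a measure of zero packing dimension. Moreover, all but a vanishing part of a singular wave packet stays within distance $t^{o(1)}$ of the origin. The set of frequencies is explicit and does not depend on the potential. We use neither Aubry duality nor any identity specific to the cosine, and we make no assumption on the acceleration. The precise statements are in Section \ref{sc: results}.

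\section{Preliminaries}

The letters $c$ and $C$ denote positive constants which may change from line to line. They may depend on $V$, $\alpha$ and the energy under consideration. We write $\|x\|_\T$ for the distance from $x \in \R$ to $\Z$.

\subsection{Continued fractions}
\label{sc: fractions}

Let $\alpha = [a_1, a_2, \dots]$ have convergents $p_n/q_n$. We will use that $q_{n+1} \geq a_{n+1}q_n$, that $q_n \geq 2^{(n-1)/2}$, and that $|q_n\alpha - p_n| < 1/q_{n+1}$. In particular,
\begin{equation}
\label{eq: lattice}
\left| l\alpha - l\frac{p_n}{q_n} \right| < \frac{1}{q_{n+1}}, \qquad 0 \leq l < q_n,
\end{equation}
and the points $lp_n/q_n$ run over all multiples of $1/q_n$ in $\T$.

Put $\bar a_j = \min\{a_{j+1}, j^{1/4}\}$, and let $\cC$ be the set of irrational $\alpha \in (0,1)$ such that
\begin{equation}
\label{eq: generic}
\sup_{n \geq 1} \frac{\log q_n}{n} < \infty, \qquad \liminf_{n \to \infty} \frac{\bar a_1 + \dots + \bar a_n}{n \log n} > 0.
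\end{equation}
The first condition gives $q_{n+1} \leq Cq_n^C$, so every $\alpha \in \cC$ is Diophantine.

\begin{lemma}
The set $\cC$ has full Lebesgue measure.
\end{lemma}

\begin{proof}
The first condition holds almost everywhere by Lévy's theorem. With respect to the Gauss measure, $\bar a_1 + \dots + \bar a_n$ has mean at least $cn\log n$. Its variance is at most $Cn^{3/2}$, because the partial quotients are exponentially $\psi$-mixing \cite{IK}. Chebyshev's inequality and the Borel--Cantelli lemma give the second condition along powers of $2$. This suffices, as the sums increase with $n$.
\end{proof}

\subsection{Schrödinger operators}

We refer to \cite{DF} for the standard facts recalled here.

\subsubsection{Spectral measures}

The spectrum $\Sigma$ of $H_\theta$ does not depend on $\theta$. Let $\mu_\theta$ be the spectral measure of the vector $\delta_0$. Every spectral measure of $H_\theta$ is absolutely continuous with respect to $\mu_\theta + \mu_{\theta+\alpha}$. The \emph{density of states measure} is $\nu = \int_\T \mu_\theta\, d\theta$. Its distribution function $N$ is continuous, so $N$ sends $\nu$ to the Lebesgue measure on $[0,1]$.

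For $\mu_\theta$-a.e. $E$, the equation $H_\theta u = Eu$ has a solution with
\begin{equation}
\label{eq: schnol}
u_0 = 1, \qquad |u_n| \leq C(1+|n|).
\end{equation}
We also recall that, for a finite measure $\mu$, the set of $E$ such that $\log\mu(E-\eta, E+\eta)/\log\eta \to 0$ as $\eta \to 0$ has zero packing dimension \cite[Chapter 2]{Fa}.

\subsubsection{Transfer matrices}

Fix an energy $E$, and $y_0 > 0$ such that $V$ is holomorphic near the strip $|\Im z| \leq y_0$. For $z$ in this strip, define row vectors $v_j(z) \in \C^2$ by
\[ v_0 = (1,0), \qquad v_1 = (0,1), \qquad v_{j+1} + v_{j-1} = (E - V(z+j\alpha))v_j. \]
The \emph{transfer matrix} $A_k(z) \in SL(2,\C)$ has rows $v_k$ and $v_{k+1}$. It sends $(u_0,u_1)^T$ to $(u_k,u_{k+1})^T$ for any solution $u$. Let
\[ P_{j,l}(z) = \det(v_j(z), v_l(z)). \]
Then $l \mapsto P_{j,l}$ is the solution which equals $0$ at $j$ and $1$ at $j+1$, and $P_{0,k}$ is an entry of $A_k$. Moreover,
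\begin{equation}
\label{eq: covariance}
v_{j+k}(z) = v_j(z+k\alpha)A_k(z), \qquad P_{j+k,l+k}(z) = P_{j,l}(z+k\alpha).
\end{equation}
We measure growth by the quantities
\[ G_k(z) = \log\max_{0 \leq j,l \leq k}|P_{j,l}(z)|, \qquad g_k(y) = \int_\T G_k(\theta+iy)\,d\theta, \qquad k \geq 1, \]
and we write $G_k(z;E)$ when the energy has to be specified. The function $G_k$ is continuous and subharmonic, it is non-decreasing in $k$, and $0 \leq G_k \leq Ck$. For real $E$, we have $G_k(\bar z) = G_k(z)$, so $g_k$ is convex and even.

\subsubsection{Lyapunov exponent and acceleration}
\label{sc: lyapunov}

Let
\[ L(E,y) = \lim_{k\to\infty}\frac1k\int_\T \log\|A_k(\theta+iy)\|\,d\theta, \qquad L(E) = L(E,0). \]
By unique ergodicity \cite{Fu}, for each fixed $y$,
\begin{equation}
\label{eq: furman}
\max_{\theta \in \T}\log\|A_k(\theta+iy)\| \leq kL(E,y) + o(k).
\end{equation}
The Thouless formula states that $L(\zeta) = \int\log|\zeta-E'|\,d\nu(E')$ for all $\zeta \in \C$.

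By \cite{Av15}, for each real $E$ there is an integer $\kappa \geq 0$, the \emph{acceleration}, such that
\begin{equation}
\label{eq: acceleration}
L(E,y) = L(E) + 2\pi\kappa|y|
\end{equation}
for all small $|y|$. An energy $E \in \Sigma$ is \emph{supercritical} if $L(E) > 0$, \emph{critical} if $L(E) = 0$ and $\kappa \geq 1$, and \emph{subcritical} if $L(E) = \kappa = 0$.

We need two further results. The first is the quantitative estimate behind the continuity theorem of J. Bourgain and S. Jitomirskaya.

\begin{theorem}[{\cite{BJ}; see also \cite[Chapter 7]{Bo}}]
\label{thm: rate}
If $\alpha$ is Diophantine and $E \in \R$, there is $c > 0$ such that $\frac1k\int_\T\log\|A_k(\theta)\|\,d\theta \leq L(E) + k^{-c}$ for all large $k$.
\end{theorem}

The second combines Avila's almost reducibility theorem with the spectral theory of almost reducible cocycles.

\begin{theorem}[{\cite{Av23, AJ, El}}]
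\label{thm: subcritical}
If $\alpha$ is Diophantine then, for a.e. $\theta$, the spectral measures of $H_\theta$ are absolutely continuous on the set of subcritical energies.
\end{theorem}

\subsubsection{Rotation number}
\label{sc: rotation}

Let $E$ and $\theta$ be real. We measure arguments of vectors of $\R^2$ in units of $\pi$. Since $\det(v_j,v_{j+1}) = 1$, there are unique arguments $\omega_j(\theta)$ of $v_j(\theta)$ with $\omega_0 = 0$ and $0 < \omega_{j+1} - \omega_j < 1$. They are analytic functions on $\T$, and $\omega_l - \omega_j$ is an integer exactly at the zeros of $P_{j,l}$.

A real matrix of positive determinant acts on arguments by an increasing homeomorphism of $\R$ which commutes with integer translations. Such a map preserves the integer part of the difference of two arguments. Hence \eqref{eq: covariance} gives
\begin{equation}
\label{eq: additive}
|\omega_{k+l}(\theta) - \omega_k(\theta) - \omega_l(\theta+k\alpha)| \leq 1.
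\end{equation}
By Sturm's oscillation theorem, $\omega_k/k \to 1 - N(E)$. Integrating \eqref{eq: additive}, we get
\begin{equation}
\label{eq: mean_rotation}
\left|\int_\T\omega_k\,d\theta - k(1-N(E))\right| \leq 1.
\end{equation}

\begin{lemma}
\label{lemma: variation}
The total variation of $\omega_k$ on $\T$ is at most $Ck$.
\end{lemma}

\begin{proof}
For $s \in [0,1)$, the points where $\omega_k \in s + \Z$ are the real zeros of $f_s = \det((\cos\pi s,\sin\pi s), v_k)$. We have $|f_s| \leq e^{Ck}$ in the strip and $|f_s(0)| \geq e^{-Ck}|\sin\pi(\omega_k(0)-s)|$. By Jensen's inequality, $f_s$ has at most $Ck - C\log|\sin\pi(\omega_k(0)-s)|$ zeros on $\T$. The total variation is the integral over $s$ of the number of these zeros.
\end{proof}

\section{Statement of the main result}
\label{sc: results}

\begin{theorem}
\label{thm: main}
Let $\alpha \in \cC$ and let $V$ be real analytic. For a.e. $\theta \in \T$, the following holds.
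\begin{enumerate}
\item The singular part of every spectral measure of $H_\theta$ has zero packing dimension.
\item For every $\psi$ in the singular subspace of $H_\theta$ and every $\varepsilon > 0$,
\[ \lim_{t\to+\infty}\sum_{|n|>t^\varepsilon}\big|(e^{-itH_\theta}\psi)_n\big|^2 = 0. \]
Here $\varepsilon$ can be replaced by any function with $\varepsilon(t)\log\log t \to \infty$.
\end{enumerate}
Moreover, the restriction of $\nu$ to the critical energies has zero packing dimension.
\end{theorem}

For $V = 2\cos 2\pi\theta$, all energies in $\Sigma$ are critical \cite{Av15} and the spectrum is singular. We obtain the following special case.

\begin{corollary}
For the critical almost Mathieu operator with $\alpha \in \cC$, we have $\dim_P(\nu) = 0$. For a.e. $\theta$, all spectral measures have zero packing dimension, and the second assertion of Theorem \ref{thm: main} holds for every $\psi \in \ell^2(\Z)$.
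\end{corollary}

Thus the expectation in \cite[Remark 1.2]{QW} on the density of states does not hold, and the diffusive growth of the second moment found in \cite{LY} is due to a vanishing fraction of the wave packet. By \cite{JZ}, Theorem \ref{thm: main} does not extend to all irrational frequencies. We do not know whether it holds for every phase.

Theorem \ref{thm: main} will follow from a lower bound on transfer matrices. For an integer $r \geq 3$, consider the compact set
\[ \cG_r = \Big\{E \in \Sigma \;\Big|\; \min_{\theta\in\T}G_k(\theta;E) \geq \tfrac1r\log k\,\log\log k \ \text{ for all } k \geq r\Big\}, \]
and let $\cG = \bigcup_r\cG_r$. Since $e^{G_k} \leq \max_{0 \leq l \leq k}\|A_l\|^2$, at an energy in $\cG$ we have $\max_{0 \leq l \leq k}\|A_l(\theta)\| \geq k^{c\log\log k}$ for all $\theta$ and all large $k$.

\begin{theorem}
\label{thm: growth}
Let $\alpha \in \cC$ and let $V$ be real analytic. Then $\cG$ contains every supercritical energy and $\nu$-a.e. critical energy.
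\end{theorem}

\subsection{Strategy of proof}

The passage from growth to spectral and dynamical properties is the following criterion. It is in the spirit of power-law subordinacy theory \cite{JL} and of the upper bounds on transport in \cite{DT}.

\begin{proposition}
\label{prop: criterion}
Let $\alpha$ be Diophantine and $r \geq 3$. There is $C > 0$ such that the following holds for every $\theta \in \T$.
\begin{enumerate}
\item \label{item: measure} For $\mu_\theta$-a.e. $E \in \cG_r$ and all small $\eta > 0$,
\[ \mu_\theta(E-\eta,E+\eta) \geq \eta^{C/\log\log(1/\eta)}. \]
\item \label{item: dos} The same bound holds for $\nu$ at every $E \in \cG_r$ with $L(E) = 0$.
\item \label{item: transport} For every $j \in \Z$, with $R(t) = t^{C/\log\log t}$,
\[ \lim_{t\to+\infty}\big\|\one_{\{|n|>R(t)\}}\,e^{-itH_\theta}\,\one_{\cG_r}(H_\theta)\delta_j\big\| = 0. \]
\end{enumerate}
\end{proposition}

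\begin{proof}[Proof of Theorem \ref{thm: main}]
By Theorem \ref{thm: growth}, the set of energies in $\Sigma\setminus\cG$ which are not subcritical has zero $\nu$-measure. For a.e. $\theta$ it therefore has zero measure for $\mu_\theta + \mu_{\theta+\alpha}$. By Theorem \ref{thm: subcritical}, the singular subspace is then contained in the range of $\one_\cG(H_\theta)$. The assertions on packing dimension follow from the first two parts of Proposition \ref{prop: criterion}. The assertion on transport follows from the third, because the vectors $\one_{\cG_r}(H_\theta)\delta_j$ span a dense subspace of this range and $e^{-itH_\theta}$ is unitary.
\end{proof}

Proposition \ref{prop: criterion} is proved in Section \ref{sc: criterion}, and Theorem \ref{thm: growth} in Section \ref{sc: growth}. Let us describe the second proof.

When $a_{n+1}$ is large, the transfer matrix of length $q_{n+1}$ is a product of about $a_{n+1}$ slowly varying blocks of length $q_n$. If a definite proportion of them is hyperbolic, we gain a factor $e^{ca_{n+1}}$. For typical $\alpha$ these gains beat every power of $q_{n+1}$. The exponential gain is familiar from the semiclassical analysis of the almost Mathieu operator \cite{Wi, HS}. The same comparison between $e^{ca_{n+1}}$ and $q_{n+1}$ gives zero Hausdorff dimension for invariant measures of circle maps with breaks in the works of K. Khanin and S. Kocić \cite{KK} and F. Trujillo \cite{Tr}.

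There are two difficulties. First, a statement at all scales requires us to add up the gains from a positive proportion of the indices $n$, so we cannot afford to lose a power of $q_n$ at each one. We therefore work with the increments of the monotone quantity $g_k(0)$, and we study each block in a basis of maximal area, in which all earlier growth is invisible. Second, there need not be any hyperbolic blocks. We show that in this case criticality forces the rescaled trace of the blocks to converge to $2\cos 2\pi\kappa(x-x_0)$. This in turn forces $q_nN(E)$ to be close to $\frac{1}{8\kappa}\Z$, which for almost every value of $N(E)$ fails for many indices $n$.

\section{Proof of the zero packing dimension criterion}
\label{sc: criterion}

In this section, complex energies $\zeta$ range over a fixed bounded neighborhood of $\Sigma$. For a solution $u$, we write $U_n = (u_n,u_{n+1})^T$.

\begin{lemma}
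\label{lemma: oscillation}
Every nonzero solution of $H_\theta u = \zeta u$ satisfies
\[ e^{G_k(\theta;\zeta)} \leq C_0k\,\frac{\max_{0\leq n\leq k}|U_n|^2}{\min_{0\leq n\leq k}|U_n|^2}, \]
where $C_0 \geq 1$ does not depend on $k$, $\theta$, $\zeta$ or $u$.
\end{lemma}

\begin{proof}
Complete each $U_n/|U_n|$ to an orthonormal basis of determinant one. In these bases, the transfer matrix from $n$ to $n+1$ is upper triangular, with diagonal entries $(|U_{n+1}|/|U_n|)^{\pm1}$ and a bounded off-diagonal entry. The transfer matrix from $j$ to $l > j$ thus has diagonal entries $(|U_l|/|U_j|)^{\pm1}$, and its off-diagonal entry is at most
\[ C\sum_{j\leq n<l}\frac{|U_l||U_j|}{|U_{n+1}||U_n|}. \]
Finally, $|P_{j,l}|$ is bounded by the norm of this matrix.
\end{proof}

\begin{lemma}
\label{lemma: decay}
Let $E \in \Sigma$, $0 < \eta < 1$ and $K \geq 1$. Suppose that $G_k(\theta;E) \geq \log(1/\eta)$ for all $\theta \in \T$. If $|\Im\zeta| = \eta$ and $|\zeta-E| \leq K\eta$, then $L(\zeta) \geq c/(Kk^3)$ and, for all $\theta$, $j$ and $R \geq 0$,
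\[ \big\|\one_{\{|n-j|>R\}}(H_\theta-\zeta)^{-1}\delta_j\big\| \leq \frac{C}{\eta}\exp\Big(-\frac{cR}{Kk^3}\Big). \]
The constants do not depend on $E$.
\end{lemma}

\begin{proof}
Let $u$ be a nonzero solution at energy $\zeta$ which is square summable at $+\infty$, and put $S_n = \sum_{l>n}|u_l|^2$. Multiplying the equation by $\bar u_l$, summing over $l > n$ and taking imaginary parts, we get
\[ \eta S_n = |\Im(u_n\bar u_{n+1})| \leq |U_n|^2. \]
Let $\delta = 1/(8C_0Kk^2)$. We claim that $S_{n+k+1} \leq (1-\delta)S_{n-1}$ for all $n$. Otherwise,
\[ \tfrac12\eta S_{n-1} \leq |U_l|^2 \leq \delta S_{n-1}, \qquad n \leq l \leq n+k. \]
Write $M_\zeta = \exp G_k(\theta+n\alpha;\zeta)$, and define $M_E$ likewise. Lemma \ref{lemma: oscillation} gives $M_\zeta \leq 2C_0k\delta/\eta = 1/(4Kk\eta)$. By variation of constants,
\[ P^E_{j,l} = P^\zeta_{j,l} + (E-\zeta)\sum_{j<s<l}P^E_{j,s}P^\zeta_{s,l}, \qquad j < l. \]
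Hence $M_E \leq M_\zeta + \frac14M_E$, so that $M_E < 1/\eta$. This contradicts the hypothesis and proves the claim.

Thus $u$ decays exponentially, at rate at least $c/(Kk^3)$. Since $\|A_n\| = \|A_n^{-1}\| \geq |U_0|/|U_n|$, the bound on $L(\zeta)$ follows. The same argument applies at $-\infty$. The vector $(H_\theta-\zeta)^{-1}\delta_j$ has norm at most $1/\eta$ and agrees with a decaying solution on each side of $j$, which gives the second bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: criterion}]
For small $\eta$, let $k = \lceil\eta^{-C_1/\log\log(1/\eta)}\rceil$. If $C_1$ is large in terms of $r$, then
\begin{equation}
\label{eq: scale}
G_k(\theta;E) \geq 4\log(1/\eta) \qquad \text{for all } \theta \in \T,\ E \in \cG_r.
\end{equation}
As $\eta \to 0$, the number $k$ grows faster than any power of $\log(1/\eta)$ and more slowly than any power of $1/\eta$.

\smallskip
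(\ref{item: measure}) Let $u$ be a solution satisfying \eqref{eq: schnol}. By Lemma \ref{lemma: oscillation} and \eqref{eq: scale}, there are $n_- \in [-k-1,-1]$ and $n_+ \in [0,k]$ with $|U_{n_\pm}| \leq Ck^{3/2}\eta^2$. The restriction $\xi$ of $u$ to $(n_-,n_+]$ satisfies
\[ \xi_0 = 1, \qquad \|\xi\| \leq Ck^{3/2}, \qquad \|(H_\theta-E)\xi\| \leq Ck^{3/2}\eta^2. \]
Splitting $\xi$ with the spectral projection onto $I = (E-\eta,E+\eta)$, we find
\[ 1 \leq \mu_\theta(I)^{1/2}\|\xi\| + \eta^{-1}\|(H_\theta-E)\xi\|. \]
The last term tends to zero. Hence $\mu_\theta(I) \geq k^{-4}$ for small $\eta$.

\smallskip
(\ref{item: dos}) Lemma \ref{lemma: decay} gives $L(E+i\eta) \geq c_1k^{-3}$. On the other hand, for large $s$ the transfer matrices of length $\lfloor cs\rfloor$ at the energies $E$ and $E+ie^{-s}$ differ by at most $1$ in norm. Subadditivity and Theorem \ref{thm: rate} then give $L(E+ie^{-s}) \leq Cs^{-c}$. We can thus take $s = k^C$ such that $e^{-s} < \eta$ and $L(E+ie^{-s}) \leq \frac12c_1k^{-3}$. By the Thouless formula,
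\[ \frac{c_1}{2k^3} \leq \int_{e^{-s}}^{\eta}\int\frac{y^2}{(E-E')^2+y^2}\,d\nu(E')\,\frac{dy}{y} \leq s\,\nu(E-\sqrt\eta,E+\sqrt\eta) + \eta. \]
Hence $\nu(E-\sqrt\eta,E+\sqrt\eta) \geq k^{-C}$, which is the desired bound after renaming $\eta$.

\smallskip
(\ref{item: transport}) Take $\eta = 1/t$ and $K = \log t$. Let $B$ be the $K\eta$-neighborhood of $\cG_r$ in $\R$, and consider the entire function
\[ \chi_t(\zeta) = \frac{1}{\eta\sqrt\pi}\int_Be^{-(\zeta-x)^2/\eta^2}\,dx. \]
On $\R$ we have $0 \leq \chi_t \leq 1$. Since $\cG_r$ is compact, $\chi_t \to \one_{\cG_r}$ pointwise, so $\chi_t(H_\theta)\delta_j \to \one_{\cG_r}(H_\theta)\delta_j$. It therefore suffices to estimate
\[ e^{-itH_\theta}\chi_t(H_\theta)\delta_j = \frac{1}{2\pi i}\oint e^{-it\zeta}\chi_t(\zeta)(\zeta-H_\theta)^{-1}\delta_j\,d\zeta. \]
We integrate over a rectangle around $\Sigma$ with horizontal sides on $\Im\zeta = \pm\eta$ and vertical sides at distance $1$ from $\Sigma$. On this contour $|e^{-it\zeta}\chi_t(\zeta)| \leq e^2\chi_t(\Re\zeta)$.

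Where $\dist(\Re\zeta,\cG_r) \geq 2K\eta$, the integrand has norm at most $Cte^{-K^2}$. At the other points, $|\zeta-E| \leq 3K\eta$ for some $E \in \cG_r$. There Lemma \ref{lemma: decay} bounds the restriction of the integrand to $|n-j| > k^4$ by $Cte^{-ck/K}$. Both bounds tend to zero as $t \to \infty$.
\end{proof}

\section{Proof of Theorem \ref{thm: growth}}
\label{sc: growth}

From now on the energy is real. We begin with a lower bound for the increments of $g_k$ which does not involve the growth accumulated up to length $k$.

\begin{lemma}
\label{lemma: increments}
For all $k,l \geq 1$ and $|y| \leq y_0$,
\[ g_{k+l}(y) - g_k(y) \geq lL(E,y) - \log 2. \]
\end{lemma}

\begin{proof}
For $\Im z = y$, choose measurably $j_1,j_2 \in [0,k]$ with $|P_{j_1,j_2}(z)| = e^{G_k(z)}$. Let $\Phi(z)$ be the matrix with rows $e^{-G_k(z)/2}v_{j_1}(z)$ and $e^{-G_k(z)/2}v_{j_2}(z)$. Then $|\det\Phi| = 1$, and $\Phi^{\pm1}$ is bounded. By \eqref{eq: covariance} and Cramer's rule, each entry of $\Phi(z+l\alpha)A_l(z)\Phi(z)^{-1}$ has modulus at most
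\[ \exp\big(G_{k+l}(z) - \tfrac12G_k(z) - \tfrac12G_k(z+l\alpha)\big). \]
This matrix generates a cocycle over the rotation by $l\alpha$ with Lyapunov exponent $lL(E,y)$. The exponent is at most the mean of the logarithm of the norm of the generator.
\end{proof}

The main step is the following proposition. It holds for every irrational frequency and every critical energy.

\begin{proposition}
\label{prop: key}
Let $E$ be critical, with acceleration $\kappa$. Along any sequence of indices $n$ such that
\[ a_{n+1} \to \infty \qquad\text{and}\qquad g_{q_{n+1}}(0) - g_{q_n}(0) = o(a_{n+1}), \]
we have $\|8\kappa q_nN(E)\|_\T \to 0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm: growth}]
We first show that the energies in the statement satisfy
\begin{equation}
\label{eq: mean_growth}
g_k(0) \geq c\log k\,\log\log k \qquad\text{for all large } k.
\end{equation}
For supercritical energies this follows from Lemma \ref{lemma: increments}.

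Fix $\kappa \geq 1$. The functions $\cos(16\pi\kappa q_jx)$, $j \geq 1$, are orthogonal on $[0,1]$, and $\sum_j(\bar a_j\log j/j)^2 < \infty$. By the Rademacher--Menshov theorem and Kronecker's lemma,
\[ \sum_{j\leq n}\bar a_j\cos(16\pi\kappa q_jx) = o(n) \]
for Lebesgue a.e. $x$. Hence, for $\nu$-a.e. $E$, this holds with $x = N(E)$ and all $\kappa \geq 1$.

Let $E$ be such an energy, and assume that it is critical with acceleration $\kappa$. Let $J$ be the set of $j \geq 1$ with $\|8\kappa q_jN(E)\|_\T \geq 1/8$. The indicator function of $\{\|x\|_\T \geq 1/8\}$ is at least $\frac12(2^{-1/2} - \cos 2\pi x)$, so \eqref{eq: generic} gives
\[ \sum_{j\in J,\ j\leq n}\bar a_j \geq cn\log n \]
for large $n$. By Proposition \ref{prop: key}, there are $c_1, C_1 > 0$ such that $g_{q_{j+1}}(0) - g_{q_j}(0) \geq c_1a_{j+1}$ whenever $j \in J$ and $a_{j+1} \geq C_1$. All other increments are non-negative. Therefore
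\[ g_{q_{n+1}}(0) \geq c_1(cn\log n - C_1n). \]
If $q_{n+1} \leq k < q_{n+2}$, then $n \geq c\log k$ by \eqref{eq: generic}. This proves \eqref{eq: mean_growth}.

It remains to pass from the mean of $G_k$ to its minimum. Let $M = \max_\T e^{G_k} \geq e^{g_k(0)}$, and let $P = P_{j,l}$, with $j,l \in [0,k]$, attain this maximum. By the three lines theorem, $|P| \leq CM$ on $|\Im z| \leq y_0/k$. Thus $|P'| \leq CkM$ on $\T$, and $|P| \geq M/2$ on an interval of length $c/k$. By \eqref{eq: lattice} and the Diophantine condition, every orbit of the rotation enters this interval within $k^C$ steps. Hence $G_{k+\lceil k^C\rceil}(\theta) \geq g_k(0) - \log 2$ for every $\theta$. Together with \eqref{eq: mean_growth} and the monotonicity of $G_k$ in $k$, this shows that $E \in \cG$.
\end{proof}

The rest of the paper is devoted to Proposition \ref{prop: key}.

\subsection{A local bound for subharmonic functions}

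The next lemma provides compactness at scale $1/q$ around most points of the circle.

\begin{lemma}
\label{lemma: window}
Given $K, \varepsilon > 0$, there is $C = C(K,y_0,\varepsilon)$ with the following property. Let $q \geq 1$, and let $F$ be a $1$-periodic continuous subharmonic function on $|\Im z| \leq y_0$ with $F(\bar z) = F(z)$ and $0 \leq F \leq Kq$. Then, for $\theta \in \T$ outside a set of measure $\varepsilon$,
\[ F(\theta+z/q) \leq F(\theta) + C(1+|z|^2) \qquad\text{whenever } |\Im z| \leq qy_0. \]
\end{lemma}

\begin{proof}
Let $F_0$ be the bounded harmonic extension of $F|_\R$ to the upper half-plane, and put
\[ \widehat F(x+iy) = F_0(x+i|y|) + Kq|y|/y_0. \]
By the maximum principle, $F \leq \widehat F$ in the strip, with equality on $\R$. So $\widehat F$ is subharmonic on $\C$ and harmonic off $\R$. Its Riesz representation is
\[ \widehat F(z) = \mathrm{const} + \int_\T\log|\sin\pi(z-x)|\,d\sigma(x), \]
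where $\sigma$ is a positive measure with $\pi\sigma(\T) = Kq/y_0$.

Let $f(z) = \int\pi\cot\pi(z-x)\,d\sigma(x)$. In the upper half-plane $\Re(if) > 0$, and $if(z) \to Kq/y_0$ as $\Im z \to \infty$. Since $|f|^{1/2} \leq \sqrt2\,\Re\big((if)^{1/2}\big)$, the mean value property gives Kolmogorov's bound
\[ \int_\T|f(\theta+i/q)|^{1/2}\,d\theta \leq (2Kq/y_0)^{1/2}. \]
Also, $\widehat F(\theta+i/q) - \widehat F(\theta)$ is non-negative and has mean $K/y_0$. Hence, for $\theta$ outside a set of measure $\varepsilon$, the point $z_0 = \theta+i/q$ satisfies $|f(z_0)| \leq Cq$ and $\widehat F(z_0) \leq F(\theta) + C$.

Now insert the inequality $\log|1+w| \leq \Re w + |w|^2/2$ into the product formula for the sine, and use that $\sum_{l\in\Z}|z_0-x-l|^{-2} = -q\Im(\pi\cot\pi(z_0-x))$. For every $w \in \C$, we obtain
\[ \widehat F(z_0+w) \leq \widehat F(z_0) + \big(|w| + \tfrac12q|w|^2\big)|f(z_0)|. \]
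The lemma follows by taking $w = (z-i)/q$.
\end{proof}

\subsection{Proof of Proposition \ref{prop: key}}

It is enough to prove the conclusion along a subsequence, and we pass to subsequences without further mention. All limits are taken as $n \to \infty$, and we mostly omit $n$ from the notation. We decrease $y_0$ so that \eqref{eq: acceleration} holds for $|y| \leq y_0$.

Write $q = q_n$, $a = a_{n+1}$ and $h = q(q\alpha-p_n)$, so that $|h| < 1/a$. By hypothesis, we can choose integers $m = m_n$ with
\begin{equation}
\label{eq: m}
m \to \infty, \qquad m = o(a), \qquad g_{q_{n+1}}(0) - g_q(0) = o(m).
\end{equation}
In particular $mh \to 0$, and $(m+1)q \leq q_{n+1}$ for large $n$.

Fix $y \in \R$ and let $s \in \{2,m\}$. By \eqref{eq: furman}, $g_{sq}(y_0) \leq (2\pi\kappa y_0 + o(1))sq$. Since $g_{sq}$ is convex, even and non-negative,
\[ g_{sq}(y/q) \leq g_{sq}(0) + (2\pi\kappa+o(1))s|y|. \]
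In the other direction, Lemma \ref{lemma: increments} and the inequality $g_q(y/q) \geq g_q(0)$ give
\[ g_{sq}(y/q) \geq g_q(0) + 2\pi\kappa(s-1)|y| - \log2. \]
Combining these bounds with \eqref{eq: m}, we get
\begin{equation}
\label{eq: means}
g_{mq}(y/q) - g_{2q}(y/q) = 2\pi\kappa m|y| + o(m).
\end{equation}

\subsubsection{Choice of a base point}

Let $\Omega(\theta) = \frac1q\sum_{l=0}^{q-1}\omega_{mq}(\theta+l/q)$. For $0 \leq l < q$, \eqref{eq: additive} gives
\[ |\omega_{mq}(\theta+l\alpha) - \omega_{mq}(\theta)| \leq |\omega_l(\theta+mq\alpha) - \omega_l(\theta)| + 2. \]
By Lemma \ref{lemma: variation}, the right side has $L^1$ norm at most $Cqm/q_{n+1} + 2$. By the same lemma and \eqref{eq: lattice}, replacing $l\alpha$ by $lp_n/q$ on the left changes the $L^1$ norm by at most $Cmq/q_{n+1}$. Hence $\|\omega_{mq} - \Omega\|_{L^1(\T)} \leq C$.

For a base point $\theta_n \in \T$ and a function $F$, we write
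\[ \wt F(z) = F(\theta_n+z/q). \]
By \eqref{eq: covariance}, shifting both indices of $\wt P_{j,l}$ by $q$ amounts to replacing $z$ by $z+h$. Let $G^0 = \log\max_{0\leq l\leq q}|P_{0,l}| \geq 0$. By Lemma \ref{lemma: window} and Chebyshev's inequality, we can choose $\theta_n$ so that the following conditions hold, with $C$ independent of $n$.
\begin{enumerate}[(a)]
\item Each $F \in \{G^0, G_q, G_{2q}, G_{3q}, \frac1mG_{(m+1)q}\}$ satisfies $\wt F(z) \leq \wt F(0) + C(1+|z|^2)$.
\item $G_{(m+1)q}(\theta_n) - G_q(\theta_n) = o(m)$.
\item $\int_0^2|\wt\omega_{mq}(x) - \wt\Omega(x)|\,dx \leq C$.
\end{enumerate}
Indeed, these are seven requirements, and we may arrange that each excludes a set of measure at most $1/10$.

\subsubsection{The limiting trace}

Put $\gamma_s = G_{sq}(\theta_n)$ for $s = 1,2,3$. By (b), the differences $\gamma_2-\gamma_1$ and $\gamma_3-\gamma_2$ are $o(m)$. We may assume that both converge in $[0,\infty]$.

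Choose $j_1,j_2 \in [0,q]$ with $|P_{j_1,j_2}(\theta_n)| = e^{\gamma_1}$. By Cramer's rule, at the point $\theta_n$ each $v_l$ with $0 \leq l \leq q$ has coordinates of modulus at most $1$ in the basis $(v_{j_1},v_{j_2})$. Exchanging $j_1$ and $j_2$ if necessary, we thus have
\begin{equation}
\label{eq: link}
|P_{0,j_1}(\theta_n)| \geq \tfrac12e^{G^0(\theta_n)}.
\end{equation}

Let $M_s(z)$ be the matrix whose rows are the coordinates of $\wt v_{j_1+sq}(z)$ and $\wt v_{j_2+sq}(z)$ in the basis $(\wt v_{j_1}(z),\wt v_{j_2}(z))$. The entries of $\wt P_{j_1,j_2}M_s$ are the functions $\pm\wt P_{j,l+sq}$ with $j,l \in \{j_1,j_2\}$. Moreover,
\[ M_{s+r}(z) = M_s(z+rh)M_r(z), \qquad \det M_s(z) = \frac{\wt P_{j_1,j_2}(z+sh)}{\wt P_{j_1,j_2}(z)}. \]
By (a) and Montel's theorem, the holomorphic functions
\[ D_n = e^{-\gamma_1}\wt P_{j_1,j_2}, \qquad X_n = e^{-\gamma_2}\wt P_{j_1,j_2}M_1, \qquad Y_n = e^{-\gamma_3}\wt P_{j_1,j_2}M_2 \]
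converge locally uniformly on $\C$ to entire functions $D$, $X$, $Y$, with $|D(0)| = 1$.

Let $z$ stay in a compact set on which $D \neq 0$. By (a) and Cramer's rule, and because $mh \to 0$, for each $0 \leq r \leq m$ the vectors $\wt v_l(z)$ with $rq \leq l \leq (r+1)q$ have bounded coordinates in the basis $(\wt v_{j_1+rq}(z),\wt v_{j_2+rq}(z))$. Consequently, uniformly for $1 \leq s \leq m+1$,
\begin{equation}
\label{eq: blocks}
\wt G_{sq}(z) = \gamma_1 + \max_{0\leq r\leq r'<s}\log\|M_{r'-r}(z+rh)\| + O(1).
\end{equation}
Taking $z = 0$ and $s = 2$, and using $\det M_1(0) \to 1$, we see that $X(0) \neq 0$. If $\gamma_3-\gamma_2 \to \infty$, then taking $z = 0$ and $s = 3$ shows that $Y(0) \neq 0$, since $M_1$ is $O(e^{\gamma_2-\gamma_1})$ near $0$. In that case $\det Y(0) = 0$, so $Y(0)$ is not a scalar matrix.

For $\tau \in \C$, let $\Lambda(\tau) \geq 0$ be the logarithm of the spectral radius of $\left(\begin{smallmatrix}0&1\\-1&\tau\end{smallmatrix}\right)$, and set $\Lambda(\infty) = \infty$. The function $\Lambda$ is the Green function of $\C \setminus [-2,2]$, extended by zero. It is continuous and subharmonic on $\C$.

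\begin{claim}
\label{claim: trace}
There are a closed discrete set $Z \subset \C$ and a function $\tau$, either meromorphic or identically $\infty$, such that $u = \Lambda\circ\tau$ has the following property. If $z_n \to z \notin Z$, then
\[ \frac1m\log\|M_m(z_n)\| \to u(z), \qquad \frac1m\big(\wt G_{(m\pm1)q}(z_n) - \gamma_1\big) \to u(z). \]
\end{claim}

\begin{proof}
Suppose first that $X(z)$ is a scalar matrix for all $z$. Then $\det X(0) \neq 0$, so $\gamma_2-\gamma_1$ is bounded, and $M_1 \to \pm\mathrm{Id}$ locally uniformly off the zero set $Z$ of $D$. By \eqref{eq: blocks}, the claim holds with $\tau = 2$ and $u = 0$. We call this the \emph{scalar case}.

Otherwise, for all but finitely many $\lambda \in \R$, the row vector $w = (1,\lambda)$ satisfies $\det(w,wX) \not\equiv 0$ and, if $\gamma_3-\gamma_2 \to \infty$, also $\det(w,wY) \not\equiv 0$. Fix such a $\lambda \neq 0$. Let $Z$ consist of the zeros of $D$, those of $\det(w,wX)$ and, if $\gamma_3-\gamma_2 \to \infty$, those of $\det(w,wY)$. Put
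\[ w_s(z) = \wt v_{j_1+sq}(z) + \lambda\wt v_{j_2+sq}(z), \]
and define
\[ Q_n = \det(w_0,w_1) = e^{\gamma_2}\det(w,wX_n), \qquad \tau_n = \frac{\det(w_0,w_2)}{\det(w_0,w_1)} = e^{\gamma_3-\gamma_2}\frac{\det(w,wY_n)}{\det(w,wX_n)}. \]
The linear relation between three vectors in the plane reads
\begin{equation}
\label{eq: recurrence}
w_{s+2}(z) = \tau_n(z+sh)\,w_{s+1}(z) - \frac{Q_n(z+(s+1)h)}{Q_n(z+sh)}\,w_s(z).
\end{equation}
Locally uniformly off $Z$, the functions $\tau_n$ converge to a function $\tau$ which is meromorphic or identically $\infty$. The last coefficient in \eqref{eq: recurrence} tends to $1$, uniformly for $0 \leq s \leq m+1$.

Let $W(z)$ be the matrix with rows $w$ and $wM_1(z)$. By \eqref{eq: recurrence}, the matrix $W(z+sh)M_s(z)W(z)^{-1}$ is a product of $s$ matrices of the form
\[ \begin{pmatrix}0&1\\-1+o(1)&\tau_n(z+rh)\end{pmatrix}, \qquad 0 \leq r < s. \]
Locally uniformly off $Z$, we have $\|W^{\pm1}\| \leq Ce^{\gamma_2-\gamma_1} = e^{o(m)}$.

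Let $z_n \to z \notin Z$. If $\tau(z)$ is finite, the factors at $z_n$ converge, uniformly in $r$, to one matrix of spectral radius $e^{u(z)}$. Therefore
\[ \log\|M_s(z_n)\| = su(z) + o(m), \qquad 0 \leq s \leq m. \]
Here the upper bound follows by using an adapted norm. The lower bound follows from an invariant cone if $u(z) > 0$, and from the determinant if $u(z) = 0$. The estimate is uniform when $z_n$ is replaced by $z_n+rh$ with $0 \leq r \leq m$. If $\tau \equiv \infty$, an invariant cone gives $\frac1m\log\|M_s(z_n)\| \to \infty$ for $m-2 \leq s \leq m$. In both cases, the claim follows from \eqref{eq: blocks}.
\end{proof}

\begin{claim}
\label{claim: cosine}
We have $u(z) = 2\pi\kappa|\Im z|$. In particular, the scalar case does not occur. Moreover, $\tau(z) = 2\cos 2\pi\kappa(z-x_0)$ for some $x_0 \in \R$.
\end{claim}

\begin{proof}
By (a) and (b), the functions $\frac1m(\wt G_{(m+1)q} - \gamma_1)$ are locally uniformly bounded from above. Hence $u$ is locally bounded, so $\tau$ is entire and $u$ is continuous and subharmonic.

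Let $\varphi = G_{mq} - G_{2q} \geq 0$, and set
\[ \varphi_-(z) = G_{(m-1)q}(z+q\alpha) - G_{3q}(z), \qquad \varphi_+(z) = G_{(m+1)q}(z) - G_q(z+q\alpha). \]
For $0 \leq l < q$, we have the inclusions
\[ [q,mq] \subset [l,l+mq] \subset [0,(m+1)q], \qquad [q,2q] \subset [l,l+2q] \subset [0,3q]. \]
By \eqref{eq: covariance}, they give
\begin{equation}
\label{eq: sandwich}
\varphi_-(z) \leq \varphi(z+l\alpha) \leq \varphi_+(z), \qquad 0 \leq l < q.
\end{equation}
By \eqref{eq: lattice}, the $q$ translates by $l\alpha$ of an interval of length $(1+2/a)/q$ cover $\T$, and those of an interval of length $(1-2/a)/q$ are disjoint. Since $\varphi \geq 0$, integrating \eqref{eq: sandwich} gives, for all $x,y \in \R$,
\begin{equation}
\label{eq: tiling}
\int_{x+1/a}^{x+1-1/a}\wt\varphi_-(s+iy)\,ds \leq \int_\T\varphi(\theta+iy/q)\,d\theta \leq \int_{x-1/a}^{x+1+1/a}\wt\varphi_+(s+iy)\,ds.
\end{equation}

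Subtract $\gamma_1$ from each of the four terms defining $\wt\varphi_\pm$, and divide by $m$. The resulting functions are locally uniformly bounded from above. They are bounded from below by $\frac1m\log|D_n(z)|$ or $\frac1m\log|D_n(z+h)|$, and these tend to zero in $L^1$ on every horizontal segment. Off $Z$, the two terms involving $m$ converge to $u$ by Claim \ref{claim: trace}, and the other two converge to $0$ by (a) and (b). Thus $\wt\varphi_\pm/m \to u$ in $L^1$ on horizontal segments. From \eqref{eq: means} and \eqref{eq: tiling}, we conclude that
\[ \int_x^{x+1}u(s+iy)\,ds = 2\pi\kappa|y| \qquad\text{for all } x,y \in \R. \]

Hence $u$ is $1$-periodic and, being non-negative, vanishes on $\R$. Its mean is linear in $y > 0$, so its Riesz measure vanishes in the upper half-plane. A non-negative harmonic function on a half-plane which vanishes continuously on the boundary is linear. The same holds in the lower half-plane, so $u = 2\pi\kappa|y|$.

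For $\Im z > 0$, the expanding eigenvalue of $\left(\begin{smallmatrix}0&1\\-1&\tau(z)\end{smallmatrix}\right)$ is holomorphic and has modulus $e^{2\pi\kappa\Im z}$. It therefore equals $e^{-2\pi i\kappa(z-x_0)}$ for some real $x_0$, which gives the formula for $\tau$.
\end{proof}

\subsubsection{The limiting rotation}

The trace determines the rotation of a block only up to sign and up to an integer. We first show that the rotation cannot jump.

\begin{claim}
\label{claim: continuity}
There are integers $k_n$ such that $\frac1m\wt\omega_{mq} - k_n$ converges uniformly on $[0,2]$ to a continuous function $\rho$.
\end{claim}

\begin{proof}
By (a) and \eqref{eq: link}, the functions $e^{-G^0(\theta_n)}\wt P_{0,j_1}$ converge to a nonzero entire function. So $\wt P_{0,j_1}$, like $\wt P_{j_1,j_2}$, has a bounded number of zeros in $[-1,3]$. Hence $\wt\omega_{j_1}$ and $\wt\omega_{j_2}$ have bounded oscillation on this interval. By \eqref{eq: additive}, for $j,l \in \{j_1,j_2\}$ and $x \in [0,2]$,
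\begin{equation}
\label{eq: transfer}
\wt\omega_{l+mq}(x) - \wt\omega_j(x) = \wt\omega_{mq}(x) + \wt\omega_l(0) - \wt\omega_j(0) + O(1).
\end{equation}

Fix $z_* \notin Z$ with $\Im z_* > 0$. Choose $j,l \in \{j_1,j_2\}$ corresponding to a largest entry of $M_m(z_*)$, and consider the subharmonic functions
\[ f_n = \frac1m\big(\log|\wt P_{j,l+mq}| - \gamma_1\big) \leq \frac1m\big(\wt G_{(m+1)q} - \gamma_1\big). \]
They are locally uniformly bounded from above. By Claim \ref{claim: trace}, $f_n(z_*) \to u(z_*)$ and $\limsup f_n \leq u$ off $Z$. By the compactness theorem for subharmonic functions \cite[Section 3.2]{Ho}, they converge in $L^1_{\mathrm{loc}}$ to a subharmonic function $f \leq u$ with $f(z_*) \geq u(z_*)$. The maximum principle gives $f = u$ in the upper half-plane. Since $f_n(\bar z) = f_n(z)$, it follows that $f_n \to u$ in $L^1_{\mathrm{loc}}(\C)$.

Taking Laplacians, we see that $\frac1m$ times the counting measure of the zeros of $\wt P_{j,l+mq}$ converges to $2\kappa\,dx$ on $\R$. The left side of \eqref{eq: transfer} is an integer only at these zeros. Hence, on each interval $I \subset [0,2]$, the oscillation of $\frac1m\wt\omega_{mq}$ is at most $2\kappa|I| + o(1)$. The claim follows by the Arzelà--Ascoli argument, with $k_n = \lfloor\wt\omega_{mq}(0)/m\rfloor$.
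\end{proof}

\begin{claim}
\label{claim: values}
For every $x \in [0,2]$, we have $\rho(x) \in \pm2\kappa(x-x_0) + \Z$ for some choice of sign.
\end{claim}

\begin{proof}
By continuity, we may assume that $x \notin Z$ and $|\tau(x)| < 2$. Let $I$ be a compact interval, disjoint from $Z$, with $x$ in its interior. On $I$, and for $0 \leq s \leq m+1$, the real vectors $w_s$ and $\wt v_{j_1+sq}$ are linearly independent, because $\lambda \neq 0$. Let $\beta_s$ be the argument of $w_s$ at distance less than $1$ from $\wt\omega_{j_1+sq}$. It is a continuous function on $I$.

Since $Q_n \neq 0$ on $I$, the function $\beta_1-\beta_0$ takes no integer value there, so its integer part is a constant $b = b_n$. By \eqref{eq: covariance} and the invariance of integer parts noted in Section \ref{sc: rotation},
\[ \lfloor\beta_{s+1}(x) - \beta_s(x)\rfloor = \lfloor\beta_1(x+sh) - \beta_0(x+sh)\rfloor = b, \qquad 0 \leq s \leq m. \]
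We may assume that the parity of $b$ does not depend on $n$. Define $\vartheta \in (0,1)$ by $2\cos\pi\vartheta = (-1)^b\tau(x)$. By Claim \ref{claim: cosine}, $\vartheta \in \pm2\kappa(x-x_0) + \Z$.

The vectors $w'_s = (-1)^{sb}w_s(x)$ have arguments $\beta'_s = \beta_s(x) - sb$, whose increments lie in $(0,1)$. By \eqref{eq: recurrence},
\[ w'_{s+2} = (2\cos\pi\vartheta + o(1))w'_{s+1} - (1+o(1))w'_s. \]
Fix $r \geq 1$. Apply to $w'_s,\dots,w'_{s+r}$ the matrix of positive determinant which sends the first two of them to the unit vectors with arguments $0$ and $\vartheta$. The images converge, uniformly in $s$, to the unit vectors with arguments $0,\vartheta,\dots,r\vartheta$. Hence $|\beta'_{s+r} - \beta'_s - r\vartheta| \leq 1 + o(1)$. As $r$ is arbitrary, $(\beta'_m - \beta'_0)/m \to \vartheta$.

Finally, \eqref{eq: transfer} with $j = l = j_1$ gives $\beta_m(x) - \beta_0(x) = \wt\omega_{mq}(x) + O(1)$. So $\frac1m\wt\omega_{mq}(x) - b \to \vartheta$, and $\rho(x) \in \vartheta + \Z$.
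\end{proof}

\subsubsection{End of the proof}

The function $\wt\Omega$ is $1$-periodic, and by \eqref{eq: mean_rotation} its mean is $mq(1-N(E)) + O(1)$. By (c) and Claim \ref{claim: continuity}, $\frac1m\wt\Omega - k_n \to \rho$ in $L^1[0,2]$. Hence $\rho$ extends to a continuous $1$-periodic function on $\R$, and
\begin{equation}
\label{eq: limit}
q(1-N(E)) - k_n \to \int_0^1\rho(x)\,dx.
\end{equation}

The points of $x_0 + \frac{1}{4\kappa}\Z$ divide a period into $4\kappa$ intervals of equal length. Over the interior of each one, the graphs of the functions $\pm2\kappa(x-x_0) + l$, $l \in \Z$, are pairwise disjoint. By Claim \ref{claim: values} and continuity, $\rho$ coincides there with one of these affine functions. Its mean over the interval is its value at the midpoint, which lies in $\frac14 + \frac12\Z$. Therefore
\[ \int_0^1\rho(x)\,dx \in \frac{1}{4\kappa}\Big(\kappa + \frac12\Z\Big) = \frac{1}{8\kappa}\Z. \]
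By \eqref{eq: limit}, $\|8\kappa q_nN(E)\|_\T \to 0$. This proves Proposition \ref{prop: key}. \qed

\begin{thebibliography}{99}

\bibitem{Av15} A. Avila, Global theory of one-frequency Schrödinger operators, \emph{Acta Math.} 215 (2015), 1--54.

\bibitem{Av23} A. Avila, KAM, Lyapunov exponents and the spectral dichotomy for typical one-frequency Schrödinger operators, preprint (2023).

\bibitem{AJ} A. Avila and S. Jitomirskaya, Almost localization and almost reducibility, \emph{J. Eur. Math. Soc.} 12 (2010), 93--131.

\bibitem{ALSZ} A. Avila, Y. Last, M. Shamis and Q. Zhou, On the abominable properties of the almost Mathieu operator with well approximated frequencies, arXiv:2110.07974.

\bibitem{BJK} S. Becker, S. Jitomirskaya and I. Krasovsky, Critical almost Mathieu operator: hidden singularity, gap continuity, and the Hausdorff dimension of the spectrum, arXiv:1909.04429.

\bibitem{Bo} J. Bourgain, \emph{Green's Function Estimates for Lattice Schrödinger Operators and Applications}, Ann. of Math. Stud. 158, Princeton University Press, 2005.

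\bibitem{BJ} J. Bourgain and S. Jitomirskaya, Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential, \emph{J. Stat. Phys.} 108 (2002), 1203--1218.

\bibitem{DF} D. Damanik and J. Fillman, \emph{One-Dimensional Ergodic Schrödinger Operators I. General Theory}, Grad. Stud. Math. 221, American Mathematical Society, 2022.

\bibitem{DT} D. Damanik and S. Tcheremchantsev, Upper bounds in quantum dynamics, \emph{J. Amer. Math. Soc.} 20 (2007), 799--827.

\bibitem{El} L. H. Eliasson, Floquet solutions for the 1-dimensional quasi-periodic Schrödinger equation, \emph{Comm. Math. Phys.} 146 (1992), 447--482.

\bibitem{Fa} K. Falconer, \emph{Techniques in Fractal Geometry}, Wiley, 1997.

\bibitem{Fu} A. Furman, On the multiplicative ergodic theorem for uniquely ergodic systems, \emph{Ann. Inst. H. Poincaré Probab. Statist.} 33 (1997), 797--815.

\bibitem{HS} B. Helffer and J. Sjöstrand, Analyse semi-classique pour l'équation de Harper, I and III, \emph{Mém. Soc. Math. France} 34 (1988) and 39 (1989).

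\bibitem{Ho} L. Hörmander, \emph{Notions of Convexity}, Birkhäuser, 1994.

\bibitem{IK} M. Iosifescu and C. Kraaikamp, \emph{Metrical Theory of Continued Fractions}, Kluwer, 2002.

\bibitem{JL} S. Jitomirskaya and Y. Last, Power law subordinacy and singular spectra. II. Line operators, \emph{Comm. Math. Phys.} 211 (2000), 643--658.

\bibitem{JM} S. Jitomirskaya and C. A. Marx, Dynamics and spectral theory of quasi-periodic Schrödinger-type operators, arXiv:1503.05740.

\bibitem{JZ} S. Jitomirskaya and S. Zhang, Quantitative continuity of singular continuous spectral measures and arithmetic criteria for quasiperiodic Schrödinger operators, arXiv:1510.07086.

\bibitem{KK} K. Khanin and S. Kocić, Hausdorff dimension of invariant measure of circle diffeomorphisms with a break point, \emph{Ergodic Theory Dynam. Systems} 39 (2019), 1331--1339.

\bibitem{LY} J. Li and J. You, The diffusion exponent of the critical almost Mathieu operator, arXiv:2612.27780.

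\bibitem{QW} Y. Qu and P. Wang, Almost sure lower bound for the Hausdorff dimension of the spectrum of critical AMO, arXiv:2611.33930.

\bibitem{Si} B. Simon, Equilibrium measures and capacities in spectral theory, \emph{Inverse Probl. Imaging} 1 (2007), 713--772.

\bibitem{Tr} F. Trujillo, On the Hausdorff dimension of invariant measures of piecewise smooth circle homeomorphisms, arXiv:2210.16233.

\bibitem{Wi} M. Wilkinson, Critical properties of electron eigenstates in incommensurate systems, \emph{Proc. Roy. Soc. London Ser. A} 391 (1984), 305--350.

\end{thebibliography}
\end{document}
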